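# Computing the partition function of the lattice Ising model away from the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic fully polynomial time approximation scheme for the partition function of the ferromagnetic Ising model without external field on a cube in $\mathbb Z^d$, $d\ge3$, at every temperature other than the critical one. The couplings may vary arbitrarily from edge to edge, as long as they all stay a fixed distance above the critical value, or all stay a fixed distance below it. This covers every region with plus boundary conditions throughout the ordered phase, where such a scheme was known only at very low temperatures. In the disordered phase, the result holds for the Potts model with any number of colors. Weak complex multi-spin interactions are allowed, provided that in the ordered phase they respect the spin flip. The algorithm rests on a zero-free region that does not depend on the volume. To obtain it, we prove by a short submodularity argument that correlations decay in every Ising ferromagnet on $\mathbb Z^d$ whose couplings are uniformly supercritical.

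## 1. Introduction and main results

**(1.1) The model.** Let $B=\{0,1,\ldots,N\}^d$ be a cube with $n=(N+1)^d$ vertices, and let $E$ be the set of its nearest neighbor edges. Distances are measured in the $\ell^\infty$ norm, and we write
$$Q(y,r)=\{v\in B:\ \|v-y\|\le r\},\qquad S(y,r)=\{v\in B:\ \|v-y\|=r\}.$$
Fix an integer $q\ge2$. Each edge $e$ carries a *coupling* $\beta_e\in[0,\infty]$ and a weight $x_e=e^{-\beta_e}$. The partition function of the ferromagnetic Potts model is
$$Z(x)=\sum_{\sigma:B\to\{1,\ldots,q\}}\ \prod_{\substack{e=\{u,v\}\in E\\ \sigma_u\ne\sigma_v}}x_e .$$
For $q=2$ this is the Ising model, and we then call the colors $\pm1$.

Let $\beta_c=\beta_c(d,q)$ be the critical coupling of the homogeneous model on $\mathbb Z^d$. We fix a finite $\beta>0$ and consider two regimes.

* **High temperature:** $q\ge2$, $d\ge2$, $\beta<\beta_c$, and $0\le\beta_e\le\beta$ for all $e$.
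* **Low temperature:** $q=2$, $d\ge3$, $\beta>\beta_c$, and $\beta\le\beta_e\le\infty$ for all $e$.

Fix also an integer $\rho\ge1$. A *perturbation* is a family $g=(g_v:v\in B)$, where $g_v(\sigma)\in\mathbb C$ depends only on the colors in $Q(v,\rho)$. In the low temperature regime, we require that $g_v(-\sigma)=g_v(\sigma)$. Let $\|g\|=\max_{v,\sigma}|g_v(\sigma)|$ and
$$Z(x,g)=\sum_{\sigma}\ \prod_{\substack{e=\{u,v\}\in E\\ \sigma_u\ne\sigma_v}}x_e\ \prod_{v\in B}\bigl(1+g_v(\sigma)\bigr).$$

Throughout, constants depend on $d,q,\beta,\rho$ only. In particular, they do not depend on $N$ or on the individual couplings. The letters $c,C>0$ denote constants that may change from line to line.

Our first theorem says that a small perturbation cannot make the partition function vanish.

**(1.2) Theorem.** *In each of the two regimes there is a constant $0<\delta<1$ such that*
$$|Z(x,g)|\ \ge\ 2^{-n}Z(x)\ >\ 0\qquad\text{whenever}\quad\|g\|\le\delta .$$

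The proof occupies Sections 4 and 5. The symmetry of $g$ at low temperature cannot be dropped. For example, if all couplings are infinite and $1+g_v=e^{i\theta\sigma_v}$, then $Z(x,g)=2\cos n\theta$, which vanishes at $\theta=\pi/2n$.

We say that $\widehat Z$ approximates $Z$ *within relative error* $\epsilon$ if $\widehat Z=Ze^{\zeta}$ with $|\zeta|\le\epsilon$.

**(1.3) Theorem.** *In each of the two regimes there is a deterministic algorithm with the following property. Given $N$, the weights $x$, a perturbation with $\|g\|\le\delta/2$, and $0<\epsilon<1$, it approximates $Z(x,g)$ within relative error $\epsilon$ using $(n/\epsilon)^{O(1)}$ arithmetic operations. In particular, it approximates $Z(x)$.*

Section 3 derives Theorem 1.3 from Theorem 1.2.

The exponent in the running time is not explicit. We do not treat the critical point, couplings on both sides of $\beta_c$, or the ordered phase for $q\ge3$. The planar Ising model is left out of the low temperature regime; there $Z(x)$ can be computed exactly by Pfaffians.

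**(1.4) Relation to prior work.** Jerrum and Sinclair [JS93] gave a *randomized* polynomial time approximation scheme for the ferromagnetic Ising model on any graph. Deterministic schemes are known in a non-zero external field [LSS19a], and in zero field in the uniqueness range of the regular tree [LSS19b]. On $\mathbb Z^d$, that range ends before $\beta_c$.

At the other end, Helmuth, Perkins and Regts [HPR20] used Pirogov–Sinai theory to obtain a deterministic scheme on regions of $\mathbb Z^d$ with monochromatic boundary conditions, for $\beta$ above a sufficiently large $\beta^\star(d,q)$; see also [BR19]. Borgs, Chayes, Helmuth, Perkins and Tetali [B+20] reached all temperatures for sufficiently large $q$. These low temperature results rely on a convergent expansion around the ground states, and they leave open the interval $\beta_c<\beta\le\beta^\star$ for the Ising model. Theorem 1.3 closes this interval. It also closes the gap below $\beta_c$ for every $q$.

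We pass from the absence of zeros to an algorithm by Barvinok's Taylor interpolation [Ba15], [Ba16], computing the coefficients as Patel and Regts do [PR17].

The closest precedent for Theorem 1.2 is Ott's proof [Ot20a], [Ot20b] that the pressure of the homogeneous Ising model is analytic in $\beta\ne\beta_c$; see also [DG26]. Section 4 follows his plan, which is to turn coupling from the past [PW96] into a polymer expansion. It also uses a doubling argument of Martinelli and Olivieri [MO94], adapted to random-cluster measures in [HS22], and blocks of the kind introduced by Pisztora [Pi96].

At low temperature, this plan needs a mixing estimate that holds for all admissible couplings and up to the boundary. For constant couplings on $\mathbb Z^d$, mixing is a theorem of Duminil-Copin, Goswami and Raoufi [DGR20], recently reproved in [G+26]. Both proofs use random currents. We need the estimate for arbitrary couplings in $[\beta,\infty]$, and we obtain it in Section 5 by a different argument. Its ingredients are Bodineau's theorem on slabs [Bo05] and the Griffiths–Hurst–Sherman inequality [GHS70].

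## 2. Applications

**(2.1) Subgraphs and regions.** A zero coupling deletes an edge. Hence for $\beta<\beta_c$, Theorem 1.3 applies to the Potts model on every finite subgraph of $\mathbb Z^d$. We treat each connected component separately and place it in a cube of polynomial size.

An infinite coupling contracts an edge. Let $\Lambda\subset\mathbb Z^d$ be a *region*, that is, a finite set with connected complement. Consider the Ising model on $\Lambda$ with all spins outside $\Lambda$ equal to $+1$. The padded boundary conditions of [HPR20] are of this form.

The partition function factors over the components of $\Lambda$, which are again regions. Place a component in the interior of a cube of polynomial size, and put $\beta_e=\infty$ on all edges that do not meet it. Then $Z(x)$ is twice the partition function of the component. Thus, for $d\ge3$, we obtain an approximation scheme on all regions for every $\beta>\beta_c$.

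**(2.2) Fisher zeros and competing interactions.** A small complex change of the couplings is a perturbation. So for the Ising model with $d\ge3$, every real $\beta>0$ other than $\beta_c$ has a complex neighborhood in which the partition functions of all cubes are non-zero.

We may also add weak finite range interactions of either sign. Examples are antiferromagnetic couplings across the diagonals of squares, and four-spin terms. The algorithm of [JS93] does not apply to such models.

Our mixing argument has the following consequence, which for constant couplings is the main theorem of [DGR20].

**(2.3) Theorem.** *In the low temperature regime, fix the spins on the boundary of $B$ to be $+1$. Then for all $y,z\in B$,*
$$0\ \le\ \mathbf E\,\sigma_y\sigma_z-\mathbf E\,\sigma_y\,\mathbf E\,\sigma_z\ \le\ Ce^{-c\|y-z\|}.$$

The proof is given in Section 5.

## 3. Computing the partition function

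Let $W$ be the vertex set of a finite graph with degrees at most $\Delta\ge2$. A complex function $w$ on the subsets of $W$ is *multiplicative* if $w(\emptyset)=1$ and $w(X)$ is the product of the values of $w$ on the connected components of $X$. For $Y\subset W$, let
$$F_Y(z)=\sum_{X\subset Y}w(X)z^{|X|}.$$
The next lemma is standard; see [Do96] for Part (1) and [PR17] for Part (2).

**(3.1) Lemma.** *Let $w$ be multiplicative, and let $\gamma(\Delta)=(3e\Delta2^{\Delta+1})^{-1}$.*

1. *Suppose that $|w(X)|\le\gamma(\Delta)^{|X|}$ for all $X$. Then for all $v\in Y\subset W$, we have $F_Y(1)\neq0$ and $|F_Y(1)|\ge\frac12|F_{Y\setminus v}(1)|$.*
2. *Suppose that $\Delta$ is fixed and that $w(X)$ can be computed in $e^{O(|X|)}$ operations. Then the first $m$ Taylor coefficients of $\ln F_W(z)$ at $0$ can be computed in $|W|e^{O(m)}$ operations.*

*Proof.* A vertex lies in at most $(e\Delta)^k$ connected sets of size $k$. For fixed $\Delta$, these sets can be listed in $e^{O(k)}$ operations.

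For Part (1), we use induction on $|Y|$. Let $\overline X$ consist of $X$ and its neighbors. Separating the component that contains $v$, we get
$$F_Y(1)=F_{Y\setminus v}(1)+\sum_{\substack{v\in X\subset Y\\X\text{ connected}}}w(X)F_{Y\setminus\overline X}(1).$$
By induction, $|F_{Y\setminus\overline X}(1)|\le2^{(\Delta+1)|X|}|F_{Y\setminus v}(1)|$. So the sum has absolute value at most
$$\sum_{k\ge1}3^{-k}|F_{Y\setminus v}(1)|=\tfrac12|F_{Y\setminus v}(1)|.$$

For Part (2), Möbius inversion gives $\ln F_W=\sum_X\Phi_X$, where
$$\Phi_X=\sum_{Y\subset X}(-1)^{|X\setminus Y|}\ln F_Y .$$
If each vertex is given its own variable, then $\Phi_X$ collects the monomials of $\ln F_X$ that involve every variable of $X$. Hence $\Phi_X=O(z^{|X|})$, and $\Phi_X=0$ when $X$ is disconnected. It remains to sum over the connected sets with $|X|\le m$. ∎

**(3.2) An interpolating polynomial.** Put
$$x_e(z)=1-z(1-x_e)\quad\text{at high temperature},\qquad x_e(z)=zx_e\quad\text{at low temperature},$$
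and let
$$F(z)=\frac{Z(x(z),zg)}{Z(x(0))}.$$
The denominator is $q^n$ in the first case and $2$ in the second. The polynomial $F$ has degree at most $(d+1)n$, and we want to approximate $F(1)$.

Let $W$ be the disjoint union of $E$ and $B$. Locate each edge at its *lower endpoint*, the one with the smaller coordinate. Join two elements of $W$ if their distance is at most $2\rho$. This graph has bounded degree. We claim that $F=F_W$ for a multiplicative $w$ with $|w|\le1$. Below, $X=A\cup V$ with $A\subset E$ and $V\subset B$.

At high temperature, take a uniformly random coloring and let
$$w(X)=\mathbf E\ \prod_{e=\{u,v\}\in A}(x_e-1)\mathbf 1[\sigma_u\ne\sigma_v]\ \prod_{v\in V}g_v(\sigma).$$
Different components of $X$ involve disjoint sets of vertices, so $w$ is multiplicative.

At low temperature, $A$ is the set of bichromatic edges of some coloring if and only if it meets every unit square in an even number of edges. The coloring $\sigma^A$ is then unique up to sign. For such $A$, let
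$$w(X)=\prod_{e\in A}x_e\prod_{v\in V}g_v(\sigma^A),$$
and otherwise let $w(X)=0$. The parity condition can be checked on each component of $X$ separately. The value $g_v(\sigma^A)$ depends only on the edges of $A$ in $Q(v,\rho)$. So $w$ is again multiplicative.

In both cases, $w(X)$ can be computed in $e^{O(|X|)}$ operations.

**(3.3) Proof of Theorem 1.3.** By Part (1) of Lemma 3.1, applied to $w(X)z^{|X|}$, there is a constant $\gamma>0$ such that $F(z)\ne0$ for $|z|\le\gamma$.

Let $t\in[\gamma/2,1]$. The weights $x(t)$ belong to the same regime as $x$. For $z$ near $t$, we have $Z(x(z),zg)=Z(x(t),\tilde g)$, where
$$1+\tilde g_v(\sigma)=\bigl(1+zg_v(\sigma)\bigr)\prod_e\frac{x_e(z)}{x_e(t)}.$$
The product is over the bichromatic edges with lower endpoint $v$. At low temperature each ratio is understood as $z/t$. At high temperature it is within $e^\beta|z-t|$ of $1$.

Hence $\|\tilde g\|\le\delta$ once $|z-t|$ is below a constant. By Theorem 1.2, there is a constant $\eta>0$ such that $F$ has no zeros within distance $\eta$ of $[0,1]$.

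By [Ba16, Lemma 2.2.3], there are a constant $\tau>1$ and a fixed polynomial $h$ such that $h(0)=0$, $h(1)=1$, and $h$ maps the disc $|z|\le\tau$ into this neighborhood. Thus $P=F\circ h$ has degree $O(n)$ and no zeros in the disc. By [Ba15, Lemma 3.2], the Taylor polynomial $T_m$ of $\ln P$ at $0$ satisfies
$$|\ln P(1)-T_m(1)|\le\frac{\deg P}{(m+1)\tau^m(\tau-1)}.$$
The right-hand side is at most $\epsilon$ for some $m=O(1+\ln(n/\epsilon))$.

Since $h(0)=0$, the polynomial $T_m$ is obtained from the first $m$ coefficients of $\ln F$ by substitution. Part (2) of Lemma 3.1 supplies these coefficients in $(n/\epsilon)^{O(1)}$ operations. ∎

## 4. Proof of Theorem 1.2

We express a random coloring as a function of independent variables, in such a way that each $g_v$ usually needs only a few of them. We then apply Lemma 3.1 to those variables.

**(4.1) Random-cluster measures.** The facts recalled here can be found in [Gr06]. Let $p_e=1-x_e$. A *configuration* $\omega\in\{0,1\}^E$ declares each edge open (1) or closed (0). Its *clusters* are the connected components of the open subgraph. The random-cluster measure is
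$$\phi(\omega)\ \propto\ q^{\#\text{clusters}}\prod_ep_e^{\omega_e}(1-p_e)^{1-\omega_e}.$$

If each cluster receives an independent uniform color, the resulting coloring $\sigma$ has the Potts distribution. Conversely, given $\sigma$, the bichromatic edges are closed, and each monochromatic edge $e$ is open independently with probability $p_e$. This is the Edwards–Sokal coupling.

To *wire* a set of vertices is to identify them when counting clusters. A measure with no wiring is *free*. Random-cluster measures satisfy the FKG inequality. They increase stochastically with the $p_e$ and with the wiring. Conditioning on some edges leaves a random-cluster measure on the others, with the induced wiring.

For a box $Q\subset B$, let $\phi_Q^1$ and $\phi_Q^0$ be the measures on the edges of $Q$ obtained by declaring all other edges open and closed respectively. The marginal of $\phi$ on $Q$ lies stochastically between them.

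Let $y\in B$ and let $L$ be a positive integer. We say that $\omega$ is *$L$-regular at $y$* if the following holds.

* At high temperature: no open path joins $Q(y,L)$ to $S(y,4L)$.
* At low temperature: some open path joins $Q(y,L)$ to $S(y,4L)$, and exactly one cluster of the restriction of $\omega$ to $Q(y,4L)$ meets both $Q(y,2L)$ and $S(y,3L)$. We call it the *main cluster* at $y$.

**(4.2) Proposition.** *In both regimes, the following bounds hold.*

1. *For every edge $e$ with endpoint $y$ and every $r\ge1$,*
$$\phi^1_{Q(y,r)}(e\text{ is open})-\phi^0_{Q(y,r)}(e\text{ is open})\le Cr^{-3d}.$$
2. *For every $y\in B$ and $L\le N/10$,*
$$\phi(\omega\text{ is not }L\text{-regular at }y)\le CL^{-3d}.$$

We postpone the proof to Section 5.

**(4.3) The dynamics.** To *update* an edge $e$, draw an independent uniform $U\in(0,1)$. If the endpoints of $e$ are joined by an open path avoiding $e$, open $e$ exactly when $U\le p_e$. Otherwise, open it exactly when $U\le p_e'$, where
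$$p_e'=\frac{p_e}{p_e+q(1-p_e)}\le p_e.$$
An update preserves $\phi$, and for fixed $U$ it is monotone in the configuration. A *sweep* updates all edges in a fixed order.

With probability $1-p_e+p'_e\ge1/q$, the result of an update does not depend on the current configuration. So with probability at least $q^{-|E|}$, a sweep forgets the configuration it starts from.

Let the sweeps run from time $-\infty$ to time $0$. Almost surely, forgetting sweeps occur arbitrarily far in the past, so the variables $U$ determine a unique trajectory. We call it the *stationary chain*. Its law is $\phi$ after every update.

For a box $Q$ and a starting time, the *upper chain* starts with all edges open and performs only the updates of the edges of $Q$, using the same variables $U$. The *lower chain* is defined likewise, starting with all edges closed. These restricted updates preserve $\phi^1_Q$ and $\phi^0_Q$ respectively. The stationary chain stays between the two chains. So do the upper and lower chains for a larger box or an earlier start.

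Let $a(t)$ be the supremum of the probability that the two chains for $Q(y,t)$ differ at $e$ after $t$ sweeps. The supremum is over all $N$, all couplings in the regime, and all edges $e$ with endpoint $y$. The function $a$ is non-increasing.

**(4.4) Lemma.** *We have $a(t)\le Ct^{-3d}$.*

*Proof.* Write $\psi(r)=Cr^{-3d}$ for the bound in Part (1) of Proposition 4.2.

For fixed $r$, the two chains for $Q(y,r)$ converge to their invariant measures at a rate independent of the couplings, because of the forgetting sweeps. Hence $\lim a(t)\le\psi(r)$ for every $r$, and so $a(t)\to0$.

We claim that
$$a(2t)\le\psi(r)+d(2r+1)^da(t)^2\qquad\text{for}\quad1\le r\le t.\tag{4.4.1}$$
Run the two chains for $Q(y,2t)$. Let $D$ be the event that they differ somewhere in $Q=Q(y,r)$ after $t$ sweeps. Then $\mathbf P(D)\le d(2r+1)^da(t)$.

If the chains differ at $e$ after $2t$ sweeps, then so do the chains for $Q(y,t)$ started at time $t$. The latter event is independent of $D$. So the outcomes in $D$ contribute at most $\mathbf P(D)a(t)$.

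For $i=0,1$, let $Y^i$ be the chain that starts at time $t$ from the stationary configuration on $Q$, with all other edges in state $i$, and updates only the edges of $Q$. Always $Y^0\le Y^1$. Outside $D$, both original chains agree with the stationary chain on $Q$ at time $t$, so afterwards they stay between $Y^0$ and $Y^1$.

On $Q$, the initial law of $Y^1$ is dominated by $\phi_Q^1$, and the initial law of $Y^0$ dominates $\phi_Q^0$. The updates preserve these relations. So $Y^0$ and $Y^1$ differ at $e$ with probability at most $\psi(r)$. This proves (4.4.1).

Now choose $r=\min\{t,\lfloor a(t)^{-1/(2d)}\rfloor\}$. We get
$$a(2t)\le Ct^{-3d}+Ca(t)^{3/2}.$$
For large $t$, the last term is at most $2^{-4d}a(t)$. Then $b(t)=t^{3d}a(t)$ satisfies $b(2t)\le C+2^{-d}b(t)$, so $b$ is bounded on the powers of $2$. Since $a$ is non-increasing, the lemma follows. ∎

**(4.5) Cells.** Let $L\ge\rho$ be a large constant, to be chosen later, and suppose that $N\ge10L$.

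The *block* of a vertex $v$ is $\lfloor v/L\rfloor\in\{0,\ldots,\lfloor N/L\rfloor\}^d$. The block of an edge is that of its lower endpoint. Two blocks are *adjacent* if their $\ell^\infty$ distance is $1$. We write $Q_k(u)=Q(Lu,kL)$. The edges of block $u$ lie in $Q_1(u)$.

Group the sweeps into *epochs* of $L$ sweeps each, numbered $\ldots,-2,-1,0$. A *cell* is a pair $(u,t)$ of a block and an epoch. The cell *owns* the variables $U$ used to update the edges of block $u$ in epoch $t$. Distances between cells are also measured in the $\ell^\infty$ norm.

Consider the upper and lower chains for $Q_5(u)$, started at the beginning of epoch $t-1$. We call the cell $(u,t)$ *good* if at every moment of epoch $t$, including its beginning and its end, these chains agree on $Q_4(u)$ and are $L$-regular at $Lu$. Otherwise the cell is *bad*.

Whether a cell is good depends only on the variables owned by cells within distance $5$ of it. If the cell is good, these variables also determine the stationary chain on $Q_4(u)$ throughout epoch $t$.

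Apply Lemma 4.4 to each edge of $Q_4(u)$ at the beginning of the epoch and after each of its sweeps. Apply Part (2) of Proposition 4.2 to the stationary chain at the beginning of the epoch and after each update in $Q_4(u)$. A union bound shows that a cell is bad with probability at most
$$\pi=CL^{d+1}L^{-3d}.$$
We take $L$ large enough that $\pi<1$. Cells that are congruent modulo $11$ are bad independently. Hence for every finite set $X$ of cells,
$$\mathbf P(\text{all cells of }X\text{ are bad})\le\kappa^{|X|},\qquad\text{where}\quad\kappa=\pi^{11^{-(d+1)}}.\tag{4.5.1}$$
Note that $\kappa\to0$ as $L\to\infty$.

A finite set $X$ of cells is *sealed* if every cell outside $X$ within distance $6$ of $X$ is good. Let $X_t$ be the set of blocks $u$ with $(u,t)\in X$. An edge is *visible* in epoch $t$ if its block is in $X_t$, or if it lies in $Q_4(v)$ for a cell $(v,t)\notin X$ within distance $6$ of $X$.

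**(4.6) Lemma.** *For each $X$ there is a procedure that reads only the variables owned by cells within distance $11$ of $X$ and does the following. Whenever $X$ is sealed, it finds the states of all visible edges in the stationary chain, at all moments.*

*Proof.* For visible edges of the second kind, this was noted in Section 4.5. We treat the edges of the first kind in chronological order.

Let $e$ have block $u\in X_t$. Its state at the beginning of epoch $t$ is already known, since the cell $(u,t-1)$ either belongs to $X$ or is good. To perform an update of $e$, it suffices to prove the following claim:

*If an open path avoiding $e$ joins the endpoints of $e$, then there is such a path consisting of visible edges.*

Among the blocks within distance $5$ of $X_t$, let $K$ be the connected component that contains $u$. Let $\partial K$ be the set of blocks outside $K$ that are adjacent to $K$. Each $v\in\partial K$ is at distance exactly $6$ from $X_t$. Therefore $(v,t)$ is good, the edges of $Q_4(v)$ are visible, and $e$ is not one of them. Every edge with an endpoint whose block is in $K$ is visible as well.

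Consider a maximal segment of the path whose vertices have blocks outside $K$. These blocks lie in a single component $D$ of the complement of $K$. The segment starts at a vertex $y$ and ends at a vertex $y'$, whose blocks $v$ and $v'$ lie in $D\cap\partial K$.

If the segment stays in $Q_4(v)$, or stays in $Q_4(v')$, then it is visible. At high temperature, regularity forces this. At low temperature, the only other possibility is that $y$ lies in the main cluster at $Lv$ and $y'$ lies in the main cluster at $Lv'$. We replace the segment by a path through main clusters, using two observations.

First, the main clusters at adjacent blocks $v_1,v_2\in\partial K$ intersect. Indeed, take an open path in $Q_4(v_2)$ from $Q_1(v_2)$ to $S(Lv_2,4L)$. It lies in the main cluster at $Lv_2$. It starts in $Q_2(v_1)$ and reaches $S(Lv_1,3L)$, so an initial part of it lies in the main cluster at $Lv_1$.

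Second, $D\cap\partial K$ is connected. This is a standard fact [Ti13], and we recall the argument. Suppose that it splits into non-empty sets $D_1$ and $D_2$ with no adjacent pair between them. In the adjacency graph of blocks, every triangle then contains an even number of edges between $K$ and $D_1$. Triangles generate the cycle space of this graph modulo $2$, so the same is true of every cycle. But there is a cycle that goes from $D_1$ to $D_2$ through $K$ and returns through $D$. It contains exactly one such edge, a contradiction.

Thus $y$ and $y'$ are joined within the union of the main clusters at the blocks of $D\cap\partial K$. This union is visible and avoids $e$, which proves the claim. ∎

**(4.7) Proof of Theorem 1.2.** If $N<10L$, then $n$ is bounded, and any sufficiently small $\delta$ will do. Assume that $N\ge10L$. For the Potts coloring $\sigma$, we have
$$\frac{Z(x,g)}{Z(x)}=\sum_{V\subset B}\mathbf E\prod_{v\in V}g_v(\sigma).$$
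Let $\omega$ be the final configuration of the stationary chain. We first replace each product by a random variable $G_V$ with the same expectation.

*At high temperature*, give every vertex an independent uniform color, owned by its cell in epoch $0$. Color each cluster of $\omega$ with the color of its lexicographically first vertex. For this coloring $\sigma$, let $G_V=\prod_{v\in V}g_v(\sigma)$.

*At low temperature*, let $s_e=1$ if $e$ is monochromatic and $s_e=0$ otherwise. By symmetry, $g_v$ is a function of the $s_e$ with $e$ in $Q(v,\rho)$. Extend it by zero to all $0/1$ vectors. Write $\prod_{v\in V}g_v$ as a multilinear polynomial in the $s_e$, and let $G_V$ be its value at $s_e=\omega_e/p_e$.

The Edwards–Sokal coupling gives
$$\mathbf E\prod_{e\in A}\frac{\omega_e}{p_e}=\mathbf E\prod_{e\in A}s_e\qquad\text{for all}\quad A\subset E,$$
so $G_V$ has the required expectation. An affine function bounded by $1$ on $\{0,1\}$ is bounded by $2/p_e$ on $\{0,1/p_e\}$, and $p_e\ge1-e^{-\beta}$.

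In both regimes, therefore,
$$|G_V|\le(C\delta)^{|V|}.\tag{4.7.1}$$
Moreover, $G_{V\cup V'}=G_VG_{V'}$ when the distance between $V$ and $V'$ exceeds $2\rho$.

Let $[V]$ be the set of cells $(\lfloor v/L\rfloor,0)$ with $v\in V$. Starting from $[V]$, repeatedly add all bad cells within distance $6$ of the current set. Call the result $X(V)$. For large $L$, it is almost surely finite, by (4.5.1) and a count of paths. It is then sealed. Define
$$w(X)=\sum_{V:\ [V]\subset X}\mathbf E\bigl(G_V\,\mathbf 1[X(V)=X]\bigr).$$
Then
$$\frac{Z(x,g)}{Z(x)}=\sum_Xw(X),\tag{4.7.2}$$
where the sum is over finite sets of cells and converges absolutely.

We claim that $G_V\mathbf 1[X(V)=X]$ depends only on the variables owned by cells within distance $11$ of $X$. For the indicator, this follows from Section 4.5. When the indicator is $1$, all edges of $Q(v,\rho)$ with $v\in V$ are visible in epoch $0$. At low temperature, the claim now follows from Lemma 4.6.

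At high temperature we also need the clusters of the vertices of $Q(v,\rho)$. Let $K$ be the set of blocks from the proof of Lemma 4.6 that contains the block of $v$. An open path that leaves $K$ through a block $u\in\partial K$ cannot reach $S(Lu,4L)$. So these clusters, together with all edges incident to them, are visible. The colors of their vertices are owned by cells within distance $10$ of $X$. This proves the claim.

Join two cells if their distance is at most $22$. This graph has degrees at most $\Delta=45^{d+1}$. Let $X_1,\ldots,X_k$ now denote the components of $X$, and split $V$ into $V_1,\ldots,V_k$ accordingly. Then $X(V)=X$ if and only if $X(V_i)=X_i$ for every $i$. By the claim and independence, $w$ is multiplicative.

To bound $w(X)$, group the sets $V$ according to $Y=[V]$. By (4.7.1), the bounds on $|G_V|$ in one group sum to at most $\theta^{|Y|}$, where $\theta=(1+C\delta)^{L^d}-1$. If $X(V)=X$, then all cells of $X\setminus Y$ are bad. Hence by (4.5.1),
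$$|w(X)|\le\sum_{Y\subset X}\theta^{|Y|}\kappa^{|X\setminus Y|}=(\theta+\kappa)^{|X|}.$$
Choose $L$ so that $\kappa\le\gamma(\Delta)/2$. Then choose $\delta$ so that $\theta\le\gamma(\Delta)/2$.

Now Part (1) of Lemma 3.1 applies to every finite set $W$ of cells. Remove from $W$ the cells of epoch $0$, of which there are at most $n$. The function $w$ vanishes on all non-empty subsets of what remains. Consequently,
$$\Bigl|\sum_{X\subset W}w(X)\Bigr|\ge2^{-n}.$$
Letting $W$ increase to the set of all cells and using (4.7.2), we obtain the theorem. ∎

## 5. Proofs of Proposition 4.2 and Theorem 2.3

**(5.1) Proof of Proposition 4.2 at high temperature.** We use the theorem of Duminil-Copin, Raoufi and Tassion [DRT19]. It states that for $\beta<\beta_c$, under the homogeneous measure on $[-r,r]^d$ with wired boundary, the origin is joined to the boundary with probability at most $e^{-cr}$.

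By monotonicity, the same bound holds for the event that $y$ is joined to $S(y,r)$, under both $\phi$ and $\phi^1_{Q(y,r)}$. Part (2) follows by a union bound over $Q(y,L)$.

For Part (1), let $Q=Q(y,r)$. Under $\phi_Q^1$, reveal the clusters that meet $S(y,r)$. On the remaining vertices the measure is free, and so it is dominated by $\phi^0_Q$. Hence
$$\phi^1_Q(e\text{ is open})\le e^{-cr}+\phi^0_Q(e\text{ is open}).\qquad∎$$

From now on we are in the low temperature regime.

**(5.2) Slabs.** Bodineau's theorem [Bo05] states that for $q=2$, $d\ge3$ and $\beta>\beta_c$, there is an integer $\ell$ with the following property. Under the free homogeneous measure on $\{1,\ldots,\ell\}\times\{-m,\ldots,m\}^{d-1}$, any two vertices are joined with probability bounded below by a positive constant independent of $m$.

Call a box a *slab* if it has $\ell$ vertices along one axis and its other sides are within a factor of $3$ of each other. We say that the slab is *perpendicular* to that axis. A slab is a union of a bounded number of overlapping boxes of Bodineau's shape. So the FKG inequality and monotonicity give a constant $\alpha>0$ for which the following holds.

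> **(5.2.1)** Suppose that all couplings in a slab are at least $\beta$. Then any two of its vertices are joined inside the slab with probability at least $\alpha$. This holds for any wiring, and conditionally on any states of the edges outside the slab.

For a box $R$, a vertex $y\in R$ and a set $A\subset R$, let $M_y(A)$ be the expectation of $\sigma_y$ in the Ising model on $R$ with the spins of $A$ fixed to $+1$. It equals the probability that $y$ is joined to $A$ when $A$ is wired.

On any ferromagnetic graph, this function of $A$ is increasing, by Griffiths' inequalities. It is also *submodular*:
$$M_y(A\cup v)-M_y(A)\ \ge\ M_y(A'\cup v)-M_y(A')\qquad\text{for}\quad A\subset A'.\tag{5.2.2}$$
Indeed, the inequality of [GHS70] says that all second derivatives of $\mathbf E\,\sigma_y$ with respect to non-negative external fields are non-positive. Fixed spins and infinite couplings are obtained as limits.

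The next lemma is the heart of the argument. It shows that a single fixed spin in a slab is enough to remove a constant fraction of the influence of everything behind the slab.

**(5.3) Lemma.** *Let $R\subset B$ be a box, let $A\subset R$ and let $y\in R$. Let $y_1\le t_1<\cdots<t_k$, and suppose that the sets*
$$\{v\in R:\ t_j\le v_1<t_j+\ell\},\qquad j=1,\ldots,k,$$
*are disjoint slabs, each of which meets $A$. Then for every $F\subset\{v\in R:\ v_1\ge t_k\}$,*
$$0\le M_y(A\cup F)-M_y(A)\le(1-\alpha)^{k-1}.$$
*The same holds for every coordinate axis and for either direction along it.*

*Proof.* Let $P_j=\{v\in R:v_1=t_j\}$. Let $H_j$ be the graph on $\{v\in R:v_1\le t_j\}$ formed by the edges that have an endpoint with $v_1<t_j$. For $T\subset P_j$, let $m_j(T)$ be the expectation of $\sigma_y$ on $H_j$ with the spins of $(A\cap H_j)\cup T$ fixed to $+1$. Put
$$m_j^-=m_j(\emptyset),\qquad m_j^+=m_j(P_j).$$
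By Griffiths' inequalities, $0\le m_j^-\le m_j^+\le1$ and $m_{j+1}^+\le m_j^+$. For the same reason, both $M_y(A)$ and $M_y(A\cup F)$ lie in $[m_k^-,m_k^+]$. It therefore suffices to prove that
$$m_{j+1}^-\ge m_j^-+\alpha\,(m_j^+-m_j^-),\tag{5.3.1}$$
since this gives $m_{j+1}^+-m_{j+1}^-\le(1-\alpha)(m_j^+-m_j^-)$.

Consider the random-cluster measure on $H_{j+1}$ with $A\cap H_{j+1}$ wired. Reveal the edges that are not in $H_j$. Let $T$ be the set of vertices of $P_j$ joined to $A$ by revealed open edges.

All edges of the $j$-th slab have been revealed, and this slab contains $P_j$ and a vertex of $A$. So by (5.2.1),
$$\mathbf P(v\in T)\ge\alpha\qquad\text{for every}\quad v\in P_j.$$
The wiring induced on $H_j$ identifies all of $(A\cap H_j)\cup T$. Dropping any further wiring only lowers the probability that $y$ is joined to this set. Hence
$$m_{j+1}^-\ge\mathbf E\,m_j(T).$$

Enumerate $P_j$ as $v^1,\ldots,v^s$, and let
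$$\lambda_i=m_j(\{v^1,\ldots,v^i\})-m_j(\{v^1,\ldots,v^{i-1}\})\ge0.$$
Then $\sum_i\lambda_i=m_j^+-m_j^-$. Adding the vertices of $T$ one at a time in this order and using (5.2.2), we get
$$m_j(T)\ge m_j^-+\sum_{i:\ v^i\in T}\lambda_i.$$
Taking expectations gives (5.3.1). ∎

**(5.4) Proof of Theorem 2.3.** Let $R=B$ and let $A$ be the boundary of $B$. The covariance of $\sigma_y$ and $\sigma_z$ equals
$$2\,\mathbf P(\sigma_z=1)\bigl(M_y(A\cup z)-M_y(A)\bigr).$$
Along some axis there are $\lfloor\|y-z\|/\ell\rfloor$ disjoint slabs between $y$ and $z$. Each of them meets $A$, so Lemma 5.3 gives the result. ∎

A free measure has no fixed spins. To apply Lemma 5.3 to it, we let a cluster outside the box play their role.

**(5.5) Proof of Part (1) of Proposition 4.2 at low temperature.** Let $e=\{y,z\}$ and $Q=Q(y,r)$. If $r\ge N$, then $Q=B$ and the two measures coincide. So we may assume that $r<N$ and that $r$ is large.

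Let $k=\lfloor r/4\rfloor$. After reflecting some coordinates, we may assume that $y_i+2k\le N$ for all $i$. Put $R=Q(y,k)$ and $S=S(y,k)$. The set $S$ is the union of the faces
$$F_i^\pm=\{v\in R:\ v_i=y_i\pm k\}.$$
The faces $F_i^+$ are non-empty, while some of the $F_i^-$ may be empty.

For $A\subset S$, let $f(A)$ be the probability that $e$ is open under the measure on $R$ with $A$ wired. By monotonicity, $\phi^1_Q(e\text{ is open})\le f(S)$.

*Step 1: finding a wired set.* Let $s=\lfloor\sqrt k\rfloor$. On the face $F_2^+$, consider the line of vertices
$$y+(j,k,0,\ldots,0),\qquad2\le j\le k.$$
Choose $s-1$ disjoint segments of this line, each with $s$ vertices.

Next to each segment, place a slab perpendicular to the second axis. It occupies the range $y_2+k<v_2\le y_2+k+\ell$, has the same first coordinates as the segment, and has $y_i\le v_i<y_i+s$ for $i\ge3$. These slabs are disjoint and lie in $Q\setminus R$. Each vertex of a segment is attached to its slab by one edge.

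Fix one of these slabs and a vertex $o$ in it. Under $\phi_Q^0$, condition on all edges except those of the slab and its $s$ attaching edges. An attaching edge is open with conditional probability at least $p_e'\ge c$. So by (5.2.1) and the FKG inequality, each vertex of the segment is joined to $o$ by the unconditioned edges with probability at least a constant $\alpha_1>0$. Hence, with probability at least $\alpha_1/2$, at least $\alpha_1s/2$ vertices of the segment are so joined.

We examine the $s-1$ slabs in turn. Except with probability $e^{-c\sqrt k}$, we find a set $A\subset F_2^+$ with the following two properties:

* all vertices of $A$ are joined to each other by open edges outside $R$;
* the vertices of $A$ have at least $c\sqrt k$ distinct first coordinates in $[y_1+2,y_1+k]$.

Given the edges outside $R$, the edge $e$ is then open with probability at least $f(A)$.

*Step 2: comparing $A$ with $S$.* We add the faces to $A$ one at a time, applying Lemma 5.3 at each step. At each step the slabs are chosen between $e$ and the face being added.

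* The set $A$ meets at least $c\sqrt k$ disjoint slabs of $R$ perpendicular to the first axis. So we can add $F_1^+$.
* The face $F_1^+$ meets every slab of $R$ perpendicular to any other axis. So we can add all non-empty faces $F_i^\pm$ with $i\ne1$.
* The face $F_2^+$ meets every slab of $R$ perpendicular to the first axis. So we can add $F_1^-$, if it is non-empty.

Altogether,
$$M_v(S)-M_v(A)\le Ce^{-c\sqrt k}\qquad\text{for}\quad v=y,z.$$

The Ising measure with the spins of $S$ fixed stochastically dominates the one with the spins of $A$ fixed. In a monotone coupling, the two colorings differ at $v$ with probability $\frac12(M_v(S)-M_v(A))$. In either model, the probability that $e$ is open equals $p_e\mathbf P(\sigma_y=\sigma_z)$. Hence
$$f(S)-f(A)\le Ce^{-c\sqrt k}.$$

Combining the two steps, we obtain
$$\phi_Q^1(e\text{ is open})-\phi_Q^0(e\text{ is open})\le Ce^{-c\sqrt r}.\qquad∎$$

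**(5.6) Proof of Part (2) of Proposition 4.2 at low temperature.** This is the usual slab argument, cf. [Pi96]. We may assume that $L$ is large.

The box $Q(y,4L)$ contains at least $cL$ disjoint parallel slabs that meet both $Q(y,L)$ and $S(y,4L)$. By (5.2.1), an open path joins these two sets except with probability $e^{-cL}$.

For uniqueness, consider the shells
$$T_j=\{v\in B:\ r_j\le\|v-y\|<r_j+\ell\},\qquad r_j=2L+j\ell,\quad1\le j<\lfloor L/\ell\rfloor.$$
The shell $T_j$ is the union of the $2d$ boxes
$$\{v\in Q(y,r_j+\ell-1):\ \pm(v_i-y_i)\ge r_j\}.$$
For all but at most $2d$ values of $j$, each of these boxes is either empty or a slab. We use only such $j$.

Since $N\ge10L$, for every axis at least one of its two boxes is non-empty. Non-empty boxes that belong to different axes intersect. So by (5.2.1) and the FKG inequality, any two vertices of $T_j$ are joined inside $T_j$ with probability at least $\alpha^3$, conditionally on all other edges.

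Fix $v,v'\in Q(y,2L)$. At step $j$, reveal the edges that have an endpoint at distance less than $r_j$ from $y$. If both $v$ and $v'$ are to reach $S(y,3L)$, then each of them must be joined by revealed edges to some vertex of $T_j$. The edges of $T_j$ are still unrevealed. They join these two vertices with conditional probability at least $\alpha^3$.

Hence the probability that $v$ and $v'$ both reach $S(y,3L)$ without being joined in $Q(y,4L)$ is at most $e^{-cL}$. A union bound over the pairs $v,v'$ completes the proof. ∎
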